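\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\Bi}{\mathbf{i}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\mov}{\operatorname{mov}}
\newcommand{\defect}{\operatorname{def}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\Sym}{\operatorname{Sym}}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
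\newtheorem{Rem}[Thm]{Remark}

\title[Self-extensions in categorifications]{On self-extensions in
irreducible categorifications and their tensor products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the {\bf Kleshchev--Martin conjecture}: an irreducible
representation of a symmetric group over a field of odd characteristic
has no non-split extension by itself.

This is a special case of a theorem on categorical actions of a
symmetric Kac--Moody algebra $\fg$ with connected Dynkin diagram. We show
that the simple objects of a tensor product categorification, in the
sense of Losev and Webster, all have vanishing self-extension groups
exactly when $\fg$ is simply laced and the highest weight of each factor
is a sum of distinct fundamental weights. For simply laced $\fg$ and an
arbitrary highest weight, we find all degrees in which the cyclotomic KLR
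algebra has self-extensions.

Further applications concern Hecke algebras of type A, Ariki--Koike
algebras, and principal series representations of finite classical
groups.
\end{abstract}
\maketitle

\section{Introduction}

The theory of categorical actions of a Kac--Moody algebra $\fg$ grew out
of the modular representation theory of the symmetric groups. It was
given its present form by Chuang and Rouquier \cite{CR}, Khovanov and
Lauda \cite{KL} and Rouquier \cite{Rou}. Much of its strength comes from
the fact that the linear representation on the Grothendieck group
controls features of the category which look far finer. For instance, the
simple objects are indexed by its crystal.

Less is known about how these simple objects are glued together. Losev
and Webster \cite{LW} organized part of this gluing in their notion of a
{\bf tensor product categorification}, and proved that the categories
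constructed in \cite{Web} are the only examples. Such a category is
assembled from strata, each of which is a product of weight subcategories
of irreducible categorifications. When the strata are semisimple it is a
highest weight category, and then no simple object has a non-split
extension by itself. It is natural to ask when this basic property
persists. The stratification reduces the question to the strata, but says
nothing about them.

Already for one tensor factor, the question contains an old problem. The
basic representation of $\widehat{\mathfrak{sl}}_p$ is categorified by
the modules over the symmetric groups $S_n$ in characteristic $p$. The
{\bf Kleshchev--Martin conjecture}, which goes back to the 1980s,
predicts that $\Ext^1_{S_n}(D,D)=0$ for every irreducible $D$ when $p>2$.
Kleshchev and Sheth \cite{KS} proved it when the partition labeling $D$
has at most $p-1$ parts. Geranios, Kleshchev, Morotti and Muth
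\cite{GKMM} extended this to $p+2$ parts, and among other cases treated
RoCK blocks and blocks of weight at most $7$. An analogue for Khovanov's
arc algebras, which correspond to level two weights of
$\mathfrak{sl}_\infty$, is proved in \cite{BDDHMS}.

We answer the question in every symmetric type and every characteristic.
Call a dominant weight $\nu$ {\bf multiplicity free} if
$\langle\nu,\al_i^\vee\rangle\leqslant 1$ for all $i$.

\begin{itheorem}[Thm.~\ref{Thm:tensor}, Cor.~\ref{Cor:KM}]\label{main}
Let $\fg$ be a symmetric Kac--Moody algebra with connected Dynkin
diagram, and let $\Cat$ be a tensor product categorification of
$V_{\nu_1}\otimes\cdots\otimes V_{\nu_\ell}$, where every factor is
non-trivial. Then $\Ext^1_\Cat(L,L)=0$ for all simple objects $L$ if and
only if $\fg$ is simply laced and every $\nu_k$ is multiplicity free.

In particular, the Kleshchev--Martin conjecture holds.
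\end{itheorem}

Behind this lies a more precise statement, Theorem~\ref{Thm:degrees}. For
simply laced $\fg$, the cyclotomic KLR algebra $R^\nu$ has a non-split
self-extension of degree $d$ exactly when $d$ is even and
$2\leqslant d\leqslant\max_i\langle\nu,\al_i^\vee\rangle$. We also obtain
a version for arbitrary categorical representations
(Theorem~\ref{Thm:general}), and the corresponding results for Hecke and
Ariki--Koike algebras.

The proof is by induction on the defect of a block. We transport
self-extensions along the strings of the crystal, a technique used in
\cite{GKMM}. The difficulty is that a non-split extension can become
split when it is pushed from the interior of an $i$-string to the top.
The new ingredient is to follow the action of the center, one node of the
Dynkin diagram at a time. We say that a module {\bf moves} $i$ if some
symmetric function of positive degree in the dots labeled $i$ acts on it
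non-trivially. An extension which is lost on an $i$-string moves $i$ and
no other node. After reflecting it in a neighboring node $j$, we get an
extension which moves $j$, and this one cannot be lost on an $i$-string.
For a minimal self-extension, these two facts force the top of the
$i$-string to be the highest weight vector. The calculation behind the
second fact is a form of one made by Kang and Kashiwara \cite{KK}.

Two questions are left open. We do not treat non-symmetric Cartan
matrices. Also, when self-extensions exist, as they do for symmetric
groups in characteristic $2$, we do not determine which simple objects
carry them.

\section{Irreducible categorifications}

\subsection{Definition}\label{SS:def}
Let $\K$ be any field, and let $\fg$ be the Kac--Moody algebra of a
symmetric generalized Cartan matrix $(a_{ij})_{i,j\in I}$. We do not
assume that the Dynkin diagram is connected. It may also be infinite,
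since each block below involves only finitely many nodes. We call $\fg$
{\bf simply laced} if $a_{ij}\in\{0,-1\}$ for $i\neq j$. For a weight
$\mu$ we write $\mu^i=\langle\mu,\al_i^\vee\rangle$.

For $i\neq j$, fix polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$ which are
homogeneous of degree $-a_{ij}$ and satisfy $Q_{ij}(1,0)\neq0$. Put
$Q_{ii}=0$. Let $\beta=\sum_i n_i\al_i$ have height $n=\sum_i n_i$, and
let $I^\beta$ be the set of words $\Bi=(i_1,\dots,i_n)$ in which each $i$
occurs $n_i$ times. Write $\sigma_r$ for the transposition $(r,r+1)$.

The {\bf KLR algebra} $R_\beta$ of \cite{KL,Rou} is generated by
orthogonal idempotents $e(\Bi)$, $\Bi\in I^\beta$, with sum $1$, and by
elements $y_1,\dots,y_n$ and $\psi_1,\dots,\psi_{n-1}$. The $y_r$ commute
with each other and with the idempotents. The other relations, in the
conventions of \cite{KK}, are
\begin{align*}
\psi_re(\Bi)&=e(\sigma_r\Bi)\psi_r,\qquad
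\psi_r\psi_s=\psi_s\psi_r\quad(|r-s|>1),\\
(\psi_ry_s-y_{\sigma_r(s)}\psi_r)e(\Bi)
&=\delta_{i_r,i_{r+1}}(\delta_{s,r+1}-\delta_{s,r})e(\Bi),\\
\psi_r^2e(\Bi)&=Q_{i_ri_{r+1}}(y_r,y_{r+1})e(\Bi),
\end{align*}
together with
\begin{multline*}
(\psi_{r+1}\psi_r\psi_{r+1}-\psi_r\psi_{r+1}\psi_r)e(\Bi)\\
=\delta_{i_r,i_{r+2}}
\frac{Q_{i_ri_{r+1}}(y_r,y_{r+1})-Q_{i_ri_{r+1}}(y_{r+2},y_{r+1})}
{y_r-y_{r+2}}\,e(\Bi).
\end{multline*}
It is graded by $\deg y_r=2$ and $\deg\psi_re(\Bi)=-a_{i_ri_{r+1}}$.

Fix a dominant integral weight $\nu$. The {\bf cyclotomic quotient}
$R^\nu_\beta$ is the quotient of $R_\beta$ by the ideal generated by
\begin{equation}\label{eq:z}
z=\sum_{\Bi}y_1^{\nu^{i_1}}e(\Bi),
\end{equation}
with $R^\nu_0=\K$. It is finite dimensional, so the $y_r$ are nilpotent
in it. Put $R^\nu=\bigoplus_\beta R^\nu_\beta$. By a {\bf module of
weight} $\mu=\nu-\beta$ we mean a finite dimensional
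$R^\nu_\beta$-module.

Every simple module $L$ is gradable and absolutely simple
\cite[\S3.2]{KL}. A {\bf self-extension of $L$ of degree $d$} is a graded
module $X$ with an exact sequence
\[0\to L\langle d\rangle\to X\to L\to0,\]
where $\langle d\rangle$ shifts the grading up by $d$. It splits if and
only if $X$ is semisimple as an ungraded module. The group $\Ext^1(L,L)$
is the direct sum over $d$ of the groups of such extensions. All functors
used below are graded, so they preserve the degree of a self-extension,
and we suppress grading shifts.

\subsection{The categorical action}
Let $e(\beta,i)=\sum_{\Bi\in I^\beta}e(\Bi,i)$. For a module $M$ of
weight $\nu-\beta$, put
\[E_iM=e(\beta-\al_i,i)M,\qquad
F_iM=R^\nu_{\beta+\al_i}e(\beta,i)\otimes_{R^\nu_\beta}M.\]

\begin{Thm}[Kang--Kashiwara {\cite[\S\S4--6]{KK}}]\label{Thm:KK}
The functors $E_i,F_i$ are exact, and $E_iF_j\cong F_jE_i$ for $i\neq j$.
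On modules of weight $\mu$ we have
\[
E_iF_i\cong F_iE_i\oplus\operatorname{id}^{\oplus\mu^i}
\quad(\mu^i\geqslant0),\qquad
F_iE_i\cong E_iF_i\oplus\operatorname{id}^{\oplus(-\mu^i)}
\quad(\mu^i\leqslant0).
\]
These functors make the complexified Grothendieck group into the
integrable irreducible $\fg$-module $V_\nu$.
\end{Thm}

For a non-zero module $M$ of weight $\mu$, set
\[\eps_i(M)=\max\{r\mid E_i^rM\neq0\},\qquad
\varphi_i(M)=\max\{r\mid F_i^rM\neq0\}.\]
A module is zero exactly when its class is zero. So the representation
theory of $\mathfrak{sl}_2$, applied to the vector $[M]$, gives
\begin{equation}\label{eq:string}
\varphi_i(M)-\eps_i(M)=\mu^i.
\end{equation}

\subsection{Divided powers}\label{SS:divided}
Let $\Pol_r$ be the polynomial ring in $r$ variables, and let $\Sym_r$ be
its subring of symmetric polynomials. The nilHecke algebra $R_{r\al_i}$
is isomorphic to $\End_{\Sym_r}(\Pol_r)$, a matrix algebra of size $r!$
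over $\Sym_r$. It acts on $E_i^r$ and $F_i^r$, and a primitive idempotent
cuts out exact functors $E_i^{(r)}$ and $F_i^{(r)}$. We have
\begin{equation}\label{eq:Morita}
E_i^rM\cong E_i^{(r)}M\otimes_{\Sym_r}\Pol_r
\end{equation}
as modules over $R_{\beta-r\al_i}\otimes R_{r\al_i}$. Let $K_r$ be the
simple $R_{r\al_i}$-module $\K\otimes_{\Sym_r}\Pol_r$. For $r\geqslant1$
and any one of the variables $y$, the elements $1,y,\dots,y^{r-1}$ are
linearly independent in $K_r$, and $y^r=0$.

We use the following standard facts \cite[Lemmas 3.7, 3.8]{KL}, whose
proofs do not depend on the choice of the $Q_{ij}$.

\begin{Lem}\label{Lem:top}
Let $L$ be simple and $\eps=\eps_i(L)$. Then $L^+=E_i^{(\eps)}L$ is
simple, $E_iL^+=0$, and $E_i^\eps L\cong L^+\boxtimes K_\eps$. Moreover,
if $\Ind$ denotes induction from
$R_{\beta-\eps\al_i}\otimes R_{\eps\al_i}$ to $R_\beta$, then
$E_i^\eps\Ind(L^+\boxtimes K_\eps)\cong L^+\boxtimes K_\eps$.
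\end{Lem}

At either end of a string, no extensions are lost.

\begin{Lem}\label{Lem:ends}
Let $M$ be a non-zero module of weight $\mu$.
\begin{enumerate}
\item If $E_iM=0$ and $r=\mu^i$, then $E_i^{(r)}F_i^{(r)}M\cong M$. If
$M$ is simple, or is a non-split self-extension of a simple, then so is
$F_i^{(r)}M$.
\item The same holds with $E_i$ and $F_i$ interchanged and $r=-\mu^i$.
\end{enumerate}
\end{Lem}
\begin{proof}
The two parts are symmetric, so we prove (1). By Theorem~\ref{Thm:KK},
induction and the Krull--Schmidt theorem, $E_iF_i^sM$ is a sum of
$s(r-s+1)$ copies of $F_i^{s-1}M$ for $1\leqslant s\leqslant r$. Hence
$E_i^rF_i^rM\cong M^{\oplus(r!)^2}$, and so
$E_i^{(r)}F_i^{(r)}M\cong M$.

By \eqref{eq:string}, every composition factor of $F_i^{(r)}M$ has
$\eps_i\geqslant r$, so $E_i^{(r)}$ kills none of them. Thus
$F_i^{(r)}M$ is simple if $M$ is. The claim about extensions follows from
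exactness and the isomorphism just proved.
\end{proof}

\section{The action of the center}

\subsection{Setting}
For a node $l$ and an indeterminate $u$, consider the polynomial
\[P_l(u)=P_l^\beta(u)=\sum_{\Bi\in I^\beta}e(\Bi)\prod_{s:\,i_s=l}(u-y_s).\]
Its coefficients are central in $R_\beta$ by \cite[Theorem 2.9]{KL}. All
but the leading one are nilpotent in $R^\nu_\beta$, so $P_l(u)$ acts as
$u^{n_l}$ on every semisimple module.

\begin{defi}
A module $M$ {\bf moves} the node $l$ if $P_l(u)$ does not act on $M$ as
$u^{n_l}$. We write $\mov(M)$ for the set of such nodes.
\end{defi}

Let $\chi(u)\in\Sym_r[u]$ be the product of the factors $u-y_s$ over the
last $r$ strands. Directly from the definition, on $E_i^rM$ we have
\begin{equation}\label{eq:restrict}
P_l^\beta=P_l^{\beta-r\al_i}\quad(l\neq i),\qquad
P_i^\beta=P_i^{\beta-r\al_i}\,\chi .
\end{equation}
Suppose that neither $M$ nor $E_i^{(r)}M$ moves $i$. Then $\chi(u)$ acts
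as $u^r$, so the symmetric polynomials of positive degree act by zero. By
\eqref{eq:Morita}, this proves:

\begin{Lem}\label{Lem:still}
If neither $M$ nor $E_i^{(r)}M$ moves $i$, then
$E_i^rM\cong E_i^{(r)}M\boxtimes K_r$.
\end{Lem}

\subsection{Descent}
First we describe the self-extensions which are lost on passing to the
top of a string.

\begin{Prop}\label{Prop:descent}
Let $X$ be a non-split self-extension of a simple module $L$, and let
$\eps=\eps_i(L)$. If the self-extension $X^+=E_i^{(\eps)}X$ of $L^+$
splits, then $\mov(X)=\{i\}$.
\end{Prop}
\begin{proof}
Since $X^+$ is semisimple, it moves no node.

Let $c$ be a non-leading coefficient of $P_l(u)$, with $l\neq i$. It acts
by zero on $L$, so $cX$ is either zero or the submodule $L$ of $X$. By
\eqref{eq:restrict}, we have $E_i^{(\eps)}(cX)=cX^+=0$. Since
$E_i^{(\eps)}L\neq0$, it follows that $cX=0$. Thus
$\mov(X)\subset\{i\}$.

Suppose that $X$ does not move $i$ either. By Lemma~\ref{Lem:still},
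$E_i^\eps X$ is the direct sum of two copies of $L^+\boxtimes K_\eps$.
Choose a complement $N\cong L^+\boxtimes K_\eps$ to the image of the
submodule $L\subset X$ under $E_i^\eps$. The submodule $X_1=R_\beta N$ of
$X$ is a quotient of $\Ind N$, so $E_i^\eps X_1=N$ by
Lemma~\ref{Lem:top}. Hence $X_1$ is different from $0$, $L$ and $X$. It
is therefore a complement to $L$, which is a contradiction.
\end{proof}

\subsection{Reflection}
Next we study what happens to $\mov(X)$ on crossing a whole string.

\begin{Prop}\label{Prop:reflect}
Let $\fg$ be simply laced and let $i,j$ be adjacent nodes. Let $X$ be a
module of weight $\mu$ with $E_jX=0$ and $\mov(X)=\{i\}$. Then
$F_j^{(\mu^j)}X$ moves $j$.
\end{Prop}

For the proof, we need a polynomial which kills the dot on a new strand
labeled $j$. Put
\[A_j(u)=u^{\nu^j}\sum_{\Bi\in I^\beta}e(\Bi)
\prod_{s:\,i_s\neq j}Q_{ji_s}(u,y_s).\]
This polynomial has central coefficients. Its degree is $\mu^j+2n_j$,
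where $\mu=\nu-\beta$, and its leading coefficient is a non-zero scalar.
Note also that $P_j(u)$ is invertible in $R^\nu_\beta[u^{\pm1}]$.

The next lemma is a version of the computation in \cite[\S5]{KK}. We give
a direct proof, since we need it for modules on which the center does not
act by scalars.

\begin{Lem}\label{Lem:polynomial}
Let $M$ be an $R^\nu_\beta$-module with $E_jM=0$.
\begin{enumerate}
\item The Laurent polynomial $g(u)=A_j(u)P_j(u)^{-2}$ acts on $M$ as an
element of $\End(M)[u]$.
\item If $N$ is an $R^\nu_{\beta+\al_j}$-module and $M$ is an
$R_\beta$-submodule of $E_jN$, then $g(y_{n+1})M=0$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\widehat M=R_{\beta+\al_j}e(\beta,j)\otimes_{R_\beta}M$, and let $u$
act on it by right multiplication by $y_{n+1}$ in the first factor. The
basis theorem for KLR algebras \cite[Theorem 2.5]{KL},
\cite[Theorem 3.7]{Rou} gives
\begin{equation}\label{eq:PBW}
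\widehat M=\bigoplus_{r=1}^{n+1}\psi_r\psi_{r+1}\cdots\psi_n\,M[u],
\end{equation}
with each summand isomorphic to $M[u]$ over $\K[u]$. In the summands with
$r\leqslant n$, the last label is the last label of a word occurring in
$M$, and so is not $j$. Hence $e(\beta,j)\widehat M=M[u]$.

With $z$ as in \eqref{eq:z}, consider the element
\[\theta=\psi_n\cdots\psi_1\,z\,\psi_1\cdots\psi_n\,e(\beta,j).\]
It commutes with $e(\beta,j)$, so it preserves $M[u]$. We claim that
\begin{equation}\label{eq:theta}
\theta m=(-1)^{n_j}g(u)m\qquad(m\in M).
\end{equation}
This gives (1). It also gives (2), because the induced map
$\widehat M\to N$ sends $mu^a$ to $y_{n+1}^am$, and $\theta$ acts by zero
on $N$.

To prove \eqref{eq:theta}, we extend scalars to $\K(u)$. The sum of the
terms in \eqref{eq:PBW} with index at least $r$ is stable under all the
$y_s$. On the $r$th subquotient of this filtration, $y_r$ acts as $u$ and
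the other $y_s$ act nilpotently. Thus
\[\widehat M\otimes_{\K[u]}\K(u)=N_1\oplus\cdots\oplus N_{n+1},\]
where $N_r$ is the joint generalized eigenspace on which $y_r$ has
eigenvalue $u$ and the other $y_s$ have eigenvalue $0$. Each $N_r$ has
dimension $\dim M$, and $N_{n+1}=M\otimes\K(u)$.

We use the standard intertwiners
\[
\phi_re(\Bi)=
\begin{cases}
\psi_re(\Bi)&i_r\neq i_{r+1},\\
\big(\psi_r(y_r-y_{r+1})+1\big)e(\Bi)&i_r=i_{r+1}.
\end{cases}
\]
The defining relations give $\phi_ry_s=y_{\sigma_r(s)}\phi_r$ and
$\phi_re(\Bi)=e(\sigma_r\Bi)\phi_r$, as well as
\[\phi_r^2e(\Bi)=
\big(Q_{i_ri_{r+1}}(y_r,y_{r+1})+\delta_{i_r,i_{r+1}}\big)e(\Bi).\]
It follows that $\phi_r$ exchanges $N_r$ and $N_{r+1}$, and that
$\phi_r^2$ is invertible on them. In particular,
$N_r=\phi_r\cdots\phi_nN_{n+1}$. For $r\geqslant2$, the element $z$
commutes with $\phi_r,\dots,\phi_n$ and kills $M$. Therefore
\begin{equation}\label{eq:zkills}
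zN_r=0\qquad(r\geqslant 2).
\end{equation}

The element $\psi_r$ commutes with $y_r+y_{r+1}$ and with the remaining
$y_s$. So it preserves $N_r\oplus N_{r+1}$ and each of the other $N_s$.
On vectors with $i_r\neq i_{r+1}$, the part of $\psi_r$ which exchanges
$N_r$ and $N_{r+1}$ is $\phi_r$. On vectors with $i_r=i_{r+1}$ it is
$\phi_r(y_r-y_{r+1})^{-1}$.

Now let $m\in e(\Bi)M$. The component of $\psi_1\cdots\psi_nm$ in $N_1$
is obtained by taking the exchanging part of every factor. Using
\eqref{eq:zkills}, we find
\[z\,\psi_1\cdots\psi_nm=\phi_1\cdots\phi_n\,u^{\nu^j}
\prod_{s:\,i_s=j}(y_s-u)^{-1}\,m.\]
This vector lies in $N_1$, and its image $\theta m$ under
$\psi_n\cdots\psi_1$ lies in $N_{n+1}$. So again only the exchanging
parts contribute, and
\[\theta m=\phi_n\cdots\phi_1\phi_1\cdots\phi_n\,u^{\nu^j}
\prod_{s:\,i_s=j}(u-y_s)^{-1}(y_s-u)^{-1}\,m.\]
Finally, $\phi_n\cdots\phi_1\phi_1\cdots\phi_n$ acts on
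$e(\Bi)M\otimes\K(u)$ as $\prod_{s:\,i_s\neq j}Q_{ji_s}(u,y_s)$. This
proves \eqref{eq:theta}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:reflect}]
Put $r=\mu^j$ and $X'=F_j^{(r)}X$, and suppose that $X'$ does not move
$j$. Since $X$ does not move $j$ either, Lemma~\ref{Lem:polynomial}(1)
shows that on $X$ we have
\[u^{-2n_j}A_j(u)=g(u)=\sum_{a=0}^rg_au^a,\]
with $g_a\in\End(X)$ and $g_r\in\K^\times$.

We claim that $g_a=0$ for $a<r$. There is nothing to prove if $r=0$.
Otherwise, Lemmas~\ref{Lem:ends} and~\ref{Lem:still} give
$E_j^rX'\cong X\boxtimes K_r$. We apply Lemma~\ref{Lem:polynomial}(2) to
$N=E_j^{r-1}X'$ and the submodule $X\otimes1$ of $E_jN$. It gives
\[\sum_{a=0}^rg_ax\otimes y_{n+1}^a=0\qquad(x\in X).\]
In $K_r$, the $r$th power of $y_{n+1}$ is zero and the lower powers are
linearly independent. The claim follows.

Thus $A_j(u)$ acts on $X$ as a scalar times a power of $u$. On the other
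hand, $\fg$ is simply laced. For $l$ adjacent to $j$, the polynomial
$Q_{jl}(u,v)$ is therefore a non-zero multiple of $t_lu-v$ for some
$t_l\in\K^\times$, and for the other $l\neq j$ it is a non-zero constant.
So $A_j(u)$ is a non-zero multiple of
\[u^{\nu^j}\prod_{l\text{ adjacent to }j}P_l(t_lu).\]
Every factor with $l\neq i$ acts on $X$ as a non-zero scalar times a
power of $u$. The factor with $l=i$ does not, because $X$ moves $i$. This
is a contradiction.
\end{proof}

\section{Proof of the vanishing theorem}

\subsection{Main result}

\begin{Thm}\label{Thm:degrees}
Let $\fg$ be simply laced. Some simple $R^\nu$-module has a non-split
self-extension of degree $d$ if and only if $d$ is even and
$2\leqslant d\leqslant\max_i\nu^i$.

In particular, $\Ext^1_{R^\nu}(L,L)=0$ for all simple $L$ if and only if
$\nu$ is multiplicity free.
\end{Thm}

We will deduce this from the following reduction to $\mathfrak{sl}_2$.

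\begin{Prop}\label{Prop:reduction}
Let $\fg$ be simply laced. If $R^\nu$ has a non-split self-extension of
degree $d$, then so does $R^\nu_{r\al_i}$ for some $i$ and $r$.
\end{Prop}

\subsection{Minimal self-extensions}
Define the {\bf defect} of a non-zero module of weight $\mu=\nu-\beta$ to
be the integer
\[\defect(\beta)=(\nu,\beta)-\tfrac12(\beta,\beta).\]
For symmetric groups this is the usual weight of a block. For every
integer $r$ we have
\[\defect(\beta-r\al_i)=\defect(\beta)-r(\mu^i+r).\]
By \eqref{eq:string}, the passage from $L$ to $L^+$ in
Lemma~\ref{Lem:top} lowers the defect by $\eps_i(L)\varphi_i(L)$. The two
operations of Lemma~\ref{Lem:ends} preserve it. Repeated passage to tops
of strings ends at $\beta=0$, so the defect is never negative.

\begin{proof}[Proof of Proposition \ref{Prop:reduction}]
Let $w$ be the smallest defect of a non-split self-extension of degree
$d$. Proposition~\ref{Prop:descent} has the following consequence.
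\begin{itemize}
\item[$(*)$] Let $Y$ be a non-split self-extension of a simple $S$, of
degree $d$ and defect $w$. If $\eps_i(S)>0$ and $\varphi_i(S)>0$, then
$\mov(Y)=\{i\}$.
\end{itemize}
Indeed, $Y^+$ has degree $d$ and defect less than $w$, so it splits.

Among the non-split self-extensions of degree $d$ and defect $w$, choose
one, $X$, for which $\beta$ has minimal height. Let $L$ be its
composition factor, and let $\mu=\nu-\beta$.

\smallskip
\emph{Step 1: there is exactly one node $i$ with $E_iL\neq0$. For this
node, $F_iL\neq0$ and $\mov(X)=\{i\}$.}

Since $R^\nu_0=\K$, we have $\beta\neq0$, and so $E_iL\neq0$ for some
$i$. Take any such $i$. If $F_iL=0$, then Lemma~\ref{Lem:ends}(2)
produces a non-split self-extension of the same degree and defect and of
smaller height. So $F_iL\neq0$, and $\mov(X)=\{i\}$ by $(*)$. This
equality also shows that $i$ is unique.

\smallskip
\emph{Step 2: we have $E_jE_iL=0$ for every node $j$ adjacent to $i$.}

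Suppose that $E_jE_iL\neq0$. By Step 1 we have $E_jX=0$. Put
\[r=\mu^j,\qquad L'=F_j^{(r)}L,\qquad X'=F_j^{(r)}X.\]
By Lemma~\ref{Lem:ends}, $X'$ is a non-split self-extension of the simple
module $L'$, of degree $d$ and defect $w$. By
Proposition~\ref{Prop:reflect}, it moves $j$.

We check that $L'$ lies in the interior of its $i$-string. The weight
$\mu+\al_i$ of $E_iL$ has $j$th coordinate $r-1$, and
$\eps_j(E_iL)\geqslant1$ by assumption. So \eqref{eq:string} gives
$\varphi_j(E_iL)\geqslant r$. Therefore
\[E_iF_j^rL\cong F_j^rE_iL\neq0,\]
and $E_iL'\neq0$. In addition, $E_j^rL'$ is a non-zero sum of copies of
$L$. Hence
\[E_j^rF_iL'\cong F_iE_j^rL'\neq0,\]
and $F_iL'\neq0$. Now $(*)$ gives $\mov(X')=\{i\}$. This is a
contradiction, since $X'$ moves $j$.

\smallskip
\emph{Step 3: $\beta$ is a multiple of $\al_i$.}

We claim that $E_jE_i^sL=0$ for all $j\neq i$ and $s\geqslant0$. It is
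enough to check this in the Grothendieck group, where we write $e_i$ for
the operator induced by $E_i$. If $j$ is not adjacent to $i$, then $e_i$
and $e_j$ commute, and the claim follows from Step 1. If $j$ is adjacent
to $i$, the cases $s=0$ and $s=1$ are Steps 1 and 2. The other cases
follow by induction from the Serre relation
\[e_je_i^2=2e_ie_je_i-e_i^2e_j.\]

So with $\eps=\eps_i(L)$, the non-zero module $E_i^\eps L$ is killed by
$E_j$ for every $j$, including $j=i$. This is only possible if
$\beta-\eps\al_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:degrees}]
Put $m=\nu^i$. The algebra $R^\nu_{r\al_i}$ is zero for $r>m$. For
$0\leqslant r\leqslant m$, it is a graded matrix algebra over
\[\Sym_r/(h_{m-r+1},\dots,h_m),\]
the cohomology ring of the Grassmannian of $r$-planes in $m$-space; see
\cite[\S3.3]{CR}. Here $h_s$ is the complete symmetric polynomial. Modulo
products of elements of positive degree, $h_s$ agrees up to sign with the
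$s$th elementary symmetric polynomial. So the minimal generators of this
local ring have degrees $2,4,\dots,2\min(r,m-r)$.

These are the degrees of the non-split self-extensions of the unique
simple $R^\nu_{r\al_i}$-module. As $r$ varies, they run over the even
integers $d$ with $2\leqslant d\leqslant m$. The theorem now follows from
Proposition~\ref{Prop:reduction}.
\end{proof}

\subsection{Multiple edges}
The hypothesis on $\fg$ in Theorem~\ref{Thm:degrees} is necessary.

\begin{Prop}\label{Prop:multi}
Suppose that some connected component of the Dynkin diagram contains both
a multiple edge and a node $i$ with $\nu^i>0$. Then some simple
$R^\nu$-module has a non-split self-extension.
\end{Prop}
\begin{proof}
Choose a shortest path $i_1,\dots,i_r$ from a node with $\nu^{i_1}>0$ to
an endpoint of a multiple edge. Let $i_{r+1}$ be the other endpoint. By
minimality, the entries of $\Bi=(i_1,\dots,i_{r+1})$ are distinct.

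On $\K[t]/(t^2)$, let $e(\Bi)$ act as $1$, let $y_{r+1}$ act as $t$, and
let all other generators act as $0$. Since the labels are distinct, only
the relations for $\psi_s^2$ and the cyclotomic relation need checking.
The former hold because $Q_{i_si_{s+1}}(0,0)=0$ for $s<r$, and
$Q_{i_ri_{r+1}}(0,t)$ is divisible by $t^2$. The latter holds because
$y_1$ acts as zero and $\nu^{i_1}>0$. This module is a non-split
self-extension of a one-dimensional module.
\end{proof}

\begin{Rem}
For $\widehat{\mathfrak{sl}}_2$ and its basic weight in characteristic
$2$, this module is the regular representation of $S_2$. Its simple
factor $L$ has $E_0E_1L\neq0$, so Step 2 above fails for it. The reason
is that adding $\al_i$ to a weight now lowers its $j$th coordinate by $2$
rather than $1$.
\end{Rem}

\section{Tensor products and other categorifications}

\subsection{Tensor product categorifications}
We recall what we need from \cite[\S3.2]{LW}, keeping the homogeneous
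choice of the $Q_{ij}$ from \S\ref{SS:def}. Let $\Cat$ be a tensor
product categorification of $V_{\nu_1}\otimes\cdots\otimes V_{\nu_\ell}$.
It is stratified by the set of tuples $\xi=(\mu_1,\dots,\mu_\ell)$, where
$\mu_k$ is a weight of $V_{\nu_k}$. We have $\xi'\leqslant\xi$ when the
two tuples have the same sum and
\[\mu'_1+\cdots+\mu'_k\geqslant\mu_1+\cdots+\mu_k\qquad
\text{for all }k.\]
There are Serre subcategories $\Cat_{<\xi}\subset\Cat_{\leqslant\xi}$,
and each simple object has non-zero image in exactly one of the strata
$\Cat_\xi=\Cat_{\leqslant\xi}/\Cat_{<\xi}$.

By axiom (TPC2) of \cite{LW}, the sum of the strata is the module
category of the cyclotomic KLR algebra of $\fg^{\oplus\ell}$ with highest
weight $(\nu_1,\dots,\nu_\ell)$. Thus $\Cat_\xi$ is the category of
modules over $\bigotimes_kR^{\nu_k}_{\nu_k-\mu_k}$.

\begin{Thm}\label{Thm:tensor}
Suppose that the Dynkin diagram of $\fg$ is connected and that every
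$V_{\nu_k}$ is non-trivial. Then $\Ext^1_\Cat(L,L)=0$ for all simple $L$
if and only if $\fg$ is simply laced and every $\nu_k$ is multiplicity
free.
\end{Thm}

We will use the following observation several times.

\begin{Lem}\label{Lem:quotient}
Let $\pi$ be a Serre quotient functor, and let $L$ be a simple object
with $\pi L\neq0$. Then $\pi L$ is simple, and a self-extension $X$ of
$L$ splits if $\pi X$ does.
\end{Lem}
\begin{proof}
The first claim is standard. No composition factor of $X$ is killed by
$\pi$, so $\Hom(L,X)\cong\Hom(\pi L,\pi X)$. Hence a splitting of $\pi X$
lifts to a splitting of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:tensor}]
Suppose the two conditions hold. Then $\fg^{\oplus\ell}$ is simply laced
and $(\nu_1,\dots,\nu_\ell)$ is a multiplicity free weight for it. By
Theorem~\ref{Thm:degrees}, self-extensions split in every stratum. If $L$
survives in $\Cat_\xi$, then any self-extension of $L$ lies in
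$\Cat_{\leqslant\xi}$, and it splits by Lemma~\ref{Lem:quotient}.

For the converse, note that if $\xi$ is minimal, then $\Cat_\xi$ is a
Serre subcategory of $\Cat$. So it suffices to find a minimal stratum
which contains a non-split self-extension.

Every tuple of the form $(\nu_1,\dots,\nu_{\ell-1},\mu_\ell)$ is minimal.
If $\fg$ is not simply laced, we choose $\mu_\ell$ using
Proposition~\ref{Prop:multi}.

If $\nu_k^i\geqslant2$ for some $k$ and $i$, we take
\[\xi=(\nu_1,\dots,\nu_{k-1},\ \nu_k-\al_i,\
s_i\nu_{k+1},\dots,s_i\nu_\ell),\]
where $s_i$ is the simple reflection. Any $\xi'\leqslant\xi$ has entries
$\nu_a-m_a\al_i$ with $0\leqslant m_a\leqslant\nu_a^i$. The inequalities
force $m_a=0$ for $a<k$ and $m_k\leqslant1$. Equality of the sums then
forces $\xi'=\xi$, so $\xi$ is minimal. The $k$th tensor factor of the
algebra of this stratum is $\K[y]/(y^{\nu_k^i})$, and the other factors
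are matrix algebras over $\K$. Thus the stratum contains a non-split
self-extension.
\end{proof}

\subsection{Arbitrary categorifications}
Now let $\Cat$ be any $\K$-linear abelian category in which objects have
finite length and simple objects have endomorphism algebra $\K$. Suppose
that it carries an integrable categorical $\fg$-action by exact functors,
in the sense of \cite[\S3.1]{LW}, with nilpotent dots.

Let $L_0$ be a simple object of weight $\nu$ which is killed by all the
$E_i$. Let $L$ be a simple quotient of $F_{i_n}\cdots F_{i_1}L_0$ for
some word $\Bi\in I^\beta$. If the weights of $\Cat$ are bounded above,
every simple object arises in this way.

\begin{Thm}\label{Thm:general}
If $\fg$ is simply laced and $\nu$ is multiplicity free, then
$\Ext^1_\Cat(L,L)$ embeds in $\Ext^1_\Cat(L_0,L_0)$.
\end{Thm}
\begin{proof}
Let $F_\beta$ be the sum of the functors $F_{i_n}\cdots F_{i_1}$ over all
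words in $I^\beta$. Let $E_\beta$ be its right adjoint, and put
$P=F_\beta L_0$. By Rouquier's description of the subcategory generated
by a highest weight object (\cite[\S5.1]{Rou} and
\cite[Theorem 4.25]{RouQH}), the KLR action identifies
$\End(P)^{\mathrm{op}}$ with $R^\nu_\beta$.

Let $\mathcal D$ be the full subcategory of objects $Y$ of weight
$\nu-\beta$ such that $E_\beta Y$ is a direct sum of copies of $L_0$. It
is closed under subquotients and finite sums. It contains $P$, by the
commutation relations between the $E_i$ and $F_j$. For $Y\in\mathcal D$,
put
\[H(Y)=\Hom(P,Y)=\Hom(L_0,E_\beta Y),\qquad\text{so that}\qquad
E_\beta Y=H(Y)\otimes L_0.\]
Then $H$ is exact on $\mathcal D$. So $P$ is projective in $\mathcal D$,
and $H$ is a Serre quotient functor to $R^\nu_\beta$-modules. The object
$L$ lies in $\mathcal D$, and $S=H(L)$ is non-zero and hence simple.

The exact functor $E_\beta$ induces a linear map
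\[\Ext^1_\Cat(L,L)\to\Ext^1_\Cat(S\otimes L_0,S\otimes L_0)
=\End_\K(S)\otimes\Ext^1_\Cat(L_0,L_0).\]
The algebra $R_\beta$ acts on $E_\beta$ by natural transformations, so
the image commutes with its action on $S$. Since $S$ is absolutely
simple, the image lies in
$\operatorname{id}_S\otimes\Ext^1_\Cat(L_0,L_0)$.

If a self-extension $X$ is in the kernel, then $X\in\mathcal D$. The
self-extension $H(X)$ of $S$ splits by Theorem~\ref{Thm:degrees}. So $X$
splits by Lemma~\ref{Lem:quotient}.
\end{proof}

\subsection{Consequences}
The isomorphism theorem of Brundan and Kleshchev \cite{BK} and Rouquier
\cite{Rou} translates Theorem~\ref{Thm:degrees} into classical terms.

\begin{Cor}[The Kleshchev--Martin conjecture]\label{Cor:KM}
Let $\K$ have characteristic $p>2$. Then $\Ext^1_{\K S_n}(D,D)=0$ for
every $n$ and every irreducible $\K S_n$-module $D$.
\end{Cor}
\begin{proof}
By \cite{BK}, $\K S_n$ is isomorphic to the sum of the algebras
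$R^\nu_\beta$ with $\beta$ of height $n$, where
$\fg=\widehat{\mathfrak{sl}}_p$ and $\nu$ is a fundamental weight. For
$p>2$ the Dynkin diagram is a cycle of length $p$, and so is simply
laced.
\end{proof}

Next let $q,v_1,\dots,v_\ell\in\K^\times$, with $q\neq1$ and
$\ell\geqslant 1$. Let $\mathcal H_n$ be the Ariki--Koike algebra with
relations $(T_r-q)(T_r+1)=0$ for $r\geqslant1$ and $\prod_a(T_0-v_a)=0$.
For $\ell=1$ and $\ell=2$, these are the Iwahori--Hecke algebras of types
A and B.

\begin{Cor}\label{Cor:AK}
We have $\Ext^1_{\mathcal H_n}(D,D)=0$ for all $n$ and all simple $D$ if
and only if $q\neq-1$ and $v_1,\dots,v_\ell$ are pairwise distinct.
\end{Cor}
\begin{proof}
Consider the graph with vertex set $\bigcup_av_aq^\Z$ and one edge
joining $x$ to $qx$ for each vertex $x$. Let $\nu^x$ be the number of $a$
with $v_a=x$. By \cite{BK} and the Morita equivalence of \cite{DM}, the
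algebra $\bigoplus_n\mathcal H_n$ is Morita equivalent to $R^\nu$ for
this graph. The graph is simply laced if $q\neq-1$, and each of its
components is a double edge if $q=-1$. Now apply
Theorem~\ref{Thm:degrees} and Proposition~\ref{Prop:multi}.
\end{proof}

\begin{Cor}
Let $G$ be $GL_n(\mathbb F_q)$, $Sp_{2n}(\mathbb F_q)$ or
$SO_{2n+1}(\mathbb F_q)$, with Borel subgroup $B$. Suppose that the
characteristic of $\K$ is a prime not dividing $q(q^2-1)$. Then
$\Ext^1_{\K G}(D,D)=0$ for every irreducible $\K G$-module $D$ with
$D^B\neq0$.
\end{Cor}
\begin{proof}
The order of $B$ is invertible in $\K$. So taking $B$-invariants is a
Serre quotient functor to modules over the Iwahori--Hecke algebra of $G$.
This algebra is $\mathcal H_n$, either with $\ell=1$, or with $\ell=2$
and $(v_1,v_2)=(q,-1)$. Since $q\neq\pm1$ in $\K$, the claim follows from
Corollary~\ref{Cor:AK} and Lemma~\ref{Lem:quotient}.
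\end{proof}

\end{document}
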